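\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
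\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title[Functorial resolution of ideals and foliations]{Functorial resolution of ideals and foliations by torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen functorial principalization by cobordant blow-ups so that it also resolves an arbitrary foliation, of any rank and in any dimension, in characteristic zero. The centers remain smooth, weighted and adapted to a simple normal crossings divisor, and the sequence remains functorial for smooth morphisms. On the final variety the ideal is monomial and the foliation is elementary: it is locally free and has no nilpotent isotropy. In particular it is log canonical.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

W{\l}odarczyk \cite{W} principalizes an ideal on a smooth variety with a simple normal crossings (SNC) divisor by a functorial sequence of cobordant blow-ups at smooth weighted centers. His theorem builds on \cite{ATW,McQ}; see also \cite{Qu,ABQTW}. It has since been extended to quasi-excellent schemes \cite{W2} and to ideals on foliated varieties \cite{ABTW}. The appendix of \cite{W} records the expectation that such blow-ups should also simplify the foliation itself. We prove that they do, with the same kind of centers and the same functoriality.

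Reduction of singularities of foliations is known on surfaces \cite{Se} and on threefolds \cite{Ca,Pa,MP,CRS}. In higher dimension there are local results \cite{CF}, and a global result for foliations with a full set of Darboux first integrals \cite{ABTW}. We refer to \cite{CS} for the role of the problem in birational geometry, and to \cite{LF} for locally free log canonical foliations.

We first resolve \emph{marked systems}, in which vector fields as well as functions carry weights. The obstacle is that differentiation need not produce a maximal contact. When it does not, a vector field with non-nilpotent linear part appears instead, and its center manifold may diverge. We replace this formal object by an algebraic ideal, obtained from local uniformization and Zariski's compactness theorem. Foliations are then treated by induction on their numbers of regular and semisimple directions.

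Several ingredients are borrowed. Lemma~\ref{weighting} adapts the privileged coordinates of sub-Riemannian geometry \cite{Be,LM}. We use the realization of transitive Lie algebras from \cite{GS}, Maclagan's theorem \cite{Ma}, and Temkin's induction on codimension \cite{Te}. The eigenbundle argument of Section~\ref{vertical} is modeled on the formal theory of connections, as in \cite{Ke}.

\subsection{Main Theorems}

Let $X$ be a smooth irreducible variety over a field $k$ of characteristic zero, let $E$ be an SNC divisor, and put $\cD=T_X(-\log E)$. A \emph{foliation} is a saturated subsheaf $\cF\subset\cD$ closed under brackets. It is determined by its generic fiber, so no compatibility with $E$ is assumed. Its \emph{transform} under a dominant morphism is the foliation whose generic fiber is the preimage of that of $\cF$.

At a geometric point $y$, the \emph{isotropy algebra} $\ker(\cF(y)\to\cD(y))$ acts by brackets on the \emph{normal space} $\operatorname{coker}(\cF(y)\to\cD(y))$.

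\begin{definition}
$\cF$ is \emph{elementary} at $y$ if it is locally free at $y$ and no nonzero element of the isotropy algebra acts nilpotently on the normal space.
\end{definition}

In rank one this says that a generator is either nonvanishing, as a logarithmic field, or has non-nilpotent linear part.

\subsubsection{Functorial principalization}

\begin{theorem}\label{main}
Let $\cI\subset\cO_X$ be a nonzero ideal and $\cF$ a foliation on $(X,E)$. There is a sequence of cobordant blow-ups
\[
X=X_0\leftarrow X_1\leftarrow\cdots\leftarrow X_m=X'
\]
at smooth weighted centers with the following properties.
\begin{enumerate}
\item The torus $T_i=\mathbb G_m^i$ acts on $X_i$ with finite stabilizers and a geometric quotient.
\item The union $E_i$ of the preimage of $E$ and the exceptional divisors is SNC. The centers are $T_i$-invariant and adapted to $E_i$.
\item The ideal $\cI\cO_{X'}$ is invertible and monomial in $E_m$.
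\item The transform of $\cF$ is elementary at every point of $X'$. In particular it is locally free and log canonical.
\item All centers lie over the union of $V(\cI)$ and the locus where $\cF$ is not elementary.
\item The sequence descends to weighted blow-ups of the quotients $X_i/T_i$ and $[X_i/T_i]$. Statements (3) and (4) hold on the smooth stack $[X'/T_m]$.
\item Up to trivial steps, the sequence is functorial for smooth morphisms, field extensions and group actions preserving $(E,\cI,\cF)$.
\end{enumerate}
\end{theorem}

For $\cF=0$ the sequence is that of \cite{W}.

\subsubsection{Nonembedded desingularization}

\begin{theorem}\label{nonemb}
Let $Y$ be an integral variety over $k$, and let $\cF_1\subset\cdots\subset\cF_l$ be foliations on its smooth locus. The nonembedded resolution of \cite{W} can be continued functorially, by cobordant blow-ups at smooth weighted centers adapted to the exceptional divisor, until all the $\cF_i$ are elementary.
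\end{theorem}

We do not remove resonances from elementary singularities. The construction uses Noetherian maximality, and we obtain no bound on its length.

\section{Geometry of Marked Systems}

Until Section~\ref{final} the ground field is $\mathbb C$.

\subsection{Cobordant blow-ups}

\subsubsection{Conventions}
A \emph{logarithmic variety} is a smooth irreducible variety $Y$ with an SNC divisor $E$. We also allow its base change to the strict henselization of a local ring of a variety below it. We write $\cD=T_Y(-\log E)$ and $\Omega=\cD^\vee$. A \emph{monomial} is a unit times a product of equations of components of $E$.

A \emph{center} is a filtration given locally by $J_a=(x^\alpha\mid w\cdot\alpha\ge a)$, where the $x_i$ are parameters adapted to $E$ and the $w_i$ are positive integers. It is \emph{toroidal} if all the $x_i$ are boundary equations. Its cobordant blow-up is
\[
B_+=\Spec_Y\cO_Y[t^{-1},x_it^{w_i}]\smallsetminus V(x_it^{w_i}).
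\]
A \emph{tower} is a sequence of cobordant blow-ups. In a \emph{local tower} we may also pass to torus-invariant open subsets. Vector fields are always lifted so as to kill the variables $t$. The fields $t\partial_t$ are the \emph{Euler fields}.

\subsubsection{Principalization}\label{P}
We use the following result of \cite[Section 3]{W}. Let $\cR\subset\cO_Y[t^{1/N}]$ be a finitely generated Rees algebra with nonzero positive part. Blow up the maximal admissible center adapted to $E$, pass to the controlled transform, and repeat. After finitely many steps the positive part generates the unit ideal. Each center has constant invariant, so its weights are the same at all its points. The sequence is functorial for smooth morphisms, field extensions and group actions.

Logarithmic vector fields preserving $\cR$ preserve the centers; see \cite{ABTW,W2}. At each step we rescale the grading by the least positive integer which makes the weights, and all marks in use, integral.

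\subsubsection{Taylor expansions}
Let $y\in Y$, and let $\kappa\supset\kappa(y)$ be algebraically closed. Adapted coordinates give commuting bases of $T_Y$ and of $\cD$. Expansion in these bases gives the \emph{ordinary} and the \emph{logarithmic} Taylor maps
\[
\cO_y\to Q_y,\qquad \cO_y\to S_y=\kappa[[X_1,\dots,X_n]].
\]
The first is faithfully flat. The kernel of the second is the ideal of the stratum of $E$ through $y$. The basis $\partial_i$ of $\cD$ acts on $S_y$ as $\partial/\partial X_i$.

A section $\xi$ of $\cD$ \emph{vanishes} at $y$ if its value in $\cD(y)$ is zero. The Lie derivative $L_\xi$ then induces an endomorphism of $\Omega(y)$, the \emph{linear part}. Its image lies in
\[
V_y=\m_y/(\m_y^2+\text{boundary equations}).
\]
We call $\xi$ \emph{nilpotent} at $y$ if it vanishes there and its linear part is nilpotent.

\begin{lemma}\label{persist}
Let $q$ be a point of a tower over $y$. Let $\xi$ be a $\kappa$-linear combination of logarithmic fields whose lifts are logarithmic. If $\xi$ is nilpotent at $q$, it is nilpotent at $y$.
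\end{lemma}
\begin{proof}
Logarithmic forms pull back, so $\xi$ vanishes at $y$. A vanishing field is nilpotent exactly when it is topologically nilpotent on the ordinary Taylor ring. The map $Q_y\to Q_q$ is injective, because its Jacobian has maximal rank. By Chevalley's lemma it is a topological embedding.
\end{proof}

\subsection{Marked systems and admissibility}

\begin{definition}
A \emph{marked system} $\cS$ consists of finitely many coherent submodules of $\cD$ and finitely many ideals, each with a \emph{mark} in a group $\gamma\mathbb Z\subset\mathbb Q$, $\gamma>0$. The marks of the ideals are positive. Their local generators are the \emph{letters}.

The \emph{consequences} of $\cS$ are the smallest decreasing families of submodules $\ff^a\subset\cO$ and $\fg^a\subset\cD$ which contain the letters of mark $a$ and satisfy $\ff^0=\cO$ and
\[
\ff^a\ff^b+\fg^a(\ff^b)\subset\ff^{a+b},\qquad
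\ff^a\fg^b+[\fg^a,\fg^b]\subset\fg^{a+b},\qquad
\langle\fg^a,\Omega\rangle\subset\ff^a.
\]
Systems with the same consequences are identified. We call $\cS$ \emph{proper} at $y$ if $\ff^{\gamma}\subset\m_y$. We call it \emph{null} at $y$ if $\cS+(\cD,-b)$ is proper at $y$ for some $b$.
\end{definition}

When marks are added we enlarge $\gamma\mathbb Z$. A \emph{word} is a product of consequences, regarded as operators. Its mark is the sum of their marks. Properness is a closed condition on $y$, and it can be tested in $S_y$.

A blow-up is \emph{admissible with scale} $l\ge0$ if $l\gamma\in\mathbb Z$ and $t^{la}P$ is a regular function or logarithmic field for every letter $P$ of mark $a$. For $l=0$ we require the center to be toroidal; every toroidal center qualifies. The \emph{transform} $\cS'$ consists of the letters $t^{la}P$ and the Euler field with mark $0$. Along a tower, $P$ becomes $e^{-a}P$, where $e$ is a product of the variables $t^{-1}$. Consequences transform into consequences.

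\subsection{The weighting of a proper system}

The \emph{corank} of $\cS$ at $y$ is the codimension of the space of values of $\fg^0$ in $\cD(y)$.

\begin{lemma}\label{weighting}
Suppose that $\cS$ is proper at $y$ and $\fg^{-b}=\cD$. There are coordinates $x_i$ of $S_y$ with weights $0\le w_i\le b$ for which the weighted order $\ord$ has the following properties.
\begin{enumerate}
\item $\ord f\ge a$ if and only if $(\Pi f)(0)=0$ for all words $\Pi$ of mark $>-a$.
\item Consequences of mark $a$ raise $\ord$ by at least $a$.
\item The value of $\partial/\partial x_i$ at $0$ is the value of some $\eta_i\in S_y\fg^{-w_i}$.
\end{enumerate}
The number of positive weights is the corank. Adding letters which satisfy (2) does not change $\ord$.
\end{lemma}
\begin{proof}
The values of the modules $\fg^{-a}$ form a flag, which is zero for $a<0$. Choose $\eta_i\in\fg^{-w_i}$ whose values form a basis adapted to it. Let $\ev$ be evaluation at $0$.

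If $\Pi$ has mark $-a$, then $\ev\Pi$ is a combination of the functionals $\ev\eta^\alpha$ with $w\cdot\alpha\le a$. This follows by induction on the number of factors. Permuting the factors changes $\Pi$ by shorter words of the same mark. The leftmost factor matters only through its value at $0$. So each factor in turn can be replaced by a constant, or by a combination of fields $\eta_i$, without lowering the mark.

The map $f\mapsto\sum(\eta^\alpha f)(0)x^\alpha/\alpha!$ is a ring isomorphism $S_y\to\kappa[[x]]$. In these coordinates (1) and (3) hold, and the rest follows from (1).
\end{proof}

For a valuation $\nu$ put $\nu(\xi)=\inf_f(\nu(\xi f)-\nu(f))$. A point $y$ is \emph{invariant} if $\fg^0$ preserves $\m_y$.

\begin{lemma}\label{null}
\begin{enumerate}
\item Suppose that a rational multiple $\nu$ of a divisorial valuation centered at $y$ satisfies $\nu(P)\ge a$ for all letters $P$ of mark $a$. Then $\cS$ is null at $y$.
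\item Suppose that all marks are nonnegative and $y$ is invariant. Then $\cS$ is null at $y$ if and only if it is proper and the linear parts of $\fg^\gamma$ generate a nilpotent associative algebra on $V_y$. In that case there is a valuation as in (1) which is monomial in adapted parameters.
\item On an admissible tower, null points lie over null points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $\nu(\cD)\ge-b$ for some $b$, and the inequalities pass to consequences.

(2) Necessity follows from Lemma~\ref{weighting}. Conversely, the images of the powers of the algebra form a $\fg^0$-stable flag in $V_y$. Choose parameters adapted to it. Give those of the $i$-th step the weight $C+i$, and the boundary equations the weight $3C$, with $C\gg0$. Then $\nu(\fg^0)\ge0$ and letters of positive mark have positive value. Now rescale $\nu$.

(3) By (1), a center with $l>0$ consists of null points. Away from it, and for toroidal centers, $\cD$ lifts. So the transform of $\cS+(\cD,-b)$ is contained in $\cS'+(\cD,-b)$ there.
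\end{proof}

\subsection{Maximal contact and thresholds}

\subsubsection{Frames}
A \emph{frame} with marks $w_1,\dots,w_\mu>0$ at a proper point consists of $x_i\in\ff^{w_i}$ and $\delta_i\in\fg^{-w_i}$ such that $(\delta_ix_j)$ is the identity matrix. It suffices that this matrix be invertible, by the adjugate formula. A frame of length one is a \emph{pair}. We put
\[
\cD_x=\{\xi\in\cD\mid \xi x_1=\dots=\xi x_\mu=0\}.
\]
The length of a maximal frame is the sum of the ranks of the pairings $\fg^{-w}\times\ff^w\to\kappa(y)$ for $w>0$. The \emph{defect} is the corank minus this length. It is nonnegative and upper semicontinuous on the proper locus. Frames transform into frames. So neither the corank nor the defect increases on an admissible tower, or when letters are added.

\begin{lemma}\label{split}
Suppose that $\cT$ is proper at $y$, contains $(\cD,-b)$, and has a frame $x$. \'Etale locally $Y=H\times\mathbb A^\mu$, with coordinates $x$ and boundary coming from $H$, and $\cT$ is generated by
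\[
(x_i,w_i),\qquad(\partial/\partial x_i,-w_i),\qquad\text{a system $\cT_H$ on $H$.}
\]
The letters of $\cT_H$ are finitely many Taylor coefficients of those of $\cT$. Such a product is proper exactly when $\cT_H$ is. It has the same defect, and its weighting is the product weighting. Along $x=0$, an admissible blow-up of $\cT$ is the product of $\mathbb A^\mu$ with an admissible blow-up of $\cT_H$.
\end{lemma}
\begin{proof}
We split off one pair $(x,\delta)$ at a time. Replace each other coordinate $z$ by $\sum_{j<L}(-x)^j\delta^jz/j!$. This fixes the other frame functions and multiplies boundary equations by units. Now $\delta-\partial/\partial x\in x^{L-1}\cD$, which has arbitrarily large mark for large $L$. So we may take $\delta=\partial/\partial x$.

Expand the letters in $x$ to a high order. The remainders are consequences of $(x,w)$ and $(\cD,-b)$. The coefficients are obtained by applying $x$ and $\delta$. Thus, in a letter of mark $a$, the coefficient of $x^j$ gets the mark $a-jw$, and that of $x^j\delta$ gets $a+w-jw$.

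The consequences of the product are sums of monomials in $x$ times consequences of $\cT_H$, and their multiples of $\delta$. This gives the assertions on properness, defect and weighting. Finally, if $J$ is admissible, then $x$ and $\delta$ shift $J$ by $lw$ and $-lw$. So $J$ is generated by $x$, with weight $lw$, and by $J|_H$.
\end{proof}

\subsubsection{Thresholds}
Let $x$ be a frame, possibly empty, at a null point $y$. The \emph{threshold} is the least $c\ge0$ such that $\cS+(\cD_x,-c)$ is proper at $y$. The minimum exists, because properness is a conjunction of closed conditions on $c$.

\begin{lemma}\label{acc}
Thresholds are rational. Fix a finite set of marks for the letters and the frame, and a bound $m$ for the corank. Then there is no infinite strictly increasing sequence of thresholds. In particular the null locus is closed.
\end{lemma}
\begin{proof}
Include the frame among the letters. Take coordinates of $S_y$ which include $x$, and single out at most $m$ of them, say $z_1,\dots,z_m$, again including $x$. Give the others the weight $0$. The weights $v\ge0$ on $z$ for which each letter raises the order by its mark are described by
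\[
v\cdot\alpha\ge a+v_i\quad\text{for }z^\alpha\in A_{a,i},\qquad 0\le i\le m,\quad v_0=0.
\]
Here the $A_{a,i}$ are monomial ideals which record the expansions of the letters. The threshold $c$ is at most the minimum, over this rational polyhedron, of the largest weight outside the frame.

Equality holds in suitable coordinates. Indeed, apply Lemma~\ref{weighting} for rational $c'$ decreasing to $c$, and pass to a limit $v$ of the weights. The requirement that $v$ lie in the polyhedron is a system of polynomial equations on the coefficients of an invertible change of coordinates. Every finite subsystem is solvable, so the system is solvable over an extension of $\kappa$. Thus $c$ is rational.

By \cite{Ma}, every infinite sequence of monomial ideals in $m$ variables has a subsequence which is decreasing for inclusion. Along such a subsequence for all the $A_{a,i}$, the polyhedra increase, so the thresholds do not.
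\end{proof}

\subsection{Absence of maximal contact}

In this subsection $\cT=\cS+(\cD,-c)$ is proper at $y$, has no pair there, and $c>0$. Denote the coordinates of weight zero by $u$ and the others by $z$. The graded ring of $\ord$ is $\gr=\kappa[[u]][z]$. The \emph{symbol} of a consequence of mark $a$ is its component of degree $a$. The symbols span $\kappa[[u]]$-modules $\bar\ff^a$ and $\bar\fg^a$. We write $\bar\fg$ for the graded Lie algebra $\bigoplus\bar\fg^a$.

\begin{lemma}\label{nopair}
$\bar\ff^a=0$ for all $a>0$.
\end{lemma}
\begin{proof}
The ideal of $\kappa[[u]]$ generated by all $\bar\fg^{-w}(\bar\ff^w)$ with $w>0$ is proper. It is stable under $\bar\fg^0$, which is transitive on the variables $u$, so it is zero. Take the least $a>0$ with $\bar\ff^a\ne0$. Then the symbols of the $\eta_i$ with $w_i>0$ kill $\bar\ff^a$. They generate the same $\gr$-module as the fields $\partial/\partial z_i$, a contradiction.
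\end{proof}

It follows that $\bar\fg$ is spanned by symbols of Lie words in the letters, and that its elements of nonzero degree kill $u$. These elements generate a $\kappa[[u]]$-linear ideal of $\bar\fg$. Let $\fa$ be its restriction to $u=0$, a graded Lie algebra of derivations of $\kappa[z]$. In particular, \emph{a Lie word of mark $0$ which contains a letter of nonzero mark vanishes at $y$.}

We use the following fact. If a graded Lie algebra is generated in degrees $\le A$, then its positive part is generated in degrees in $(0,A]$. Indeed, by the Jacobi identity, the sum of the subalgebra so generated and the nonpositive part is a subalgebra.

\begin{proposition}\label{cert}
If $c$ is the threshold of $\cS$ for the empty frame, then some Lie word $h$ of mark $0$ which contains a letter $(\partial_i,-c)$ has non-nilpotent linear part.
\end{proposition}
\begin{proof}
Suppose not. Let $I\subset\bar\fg$ be the ideal generated by all fields of degree $-c$, and let $\fj\subset\fa$ be its restriction. By the Engel--Jacobson theorem \cite[Chapter II]{Ja}, $\fj^0$ has nilpotent linear parts.

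\emph{Step 1: some term of the lower central series of $\fj$ vanishes at $0$.} The orbit of $0$ under $\exp\fj^{<0}$ is a graded affine space $\Spec\kappa[v]$. Its ideal consists of the $f$ for which $U(\fj)f$ vanishes at $0$. So the finitely generated algebra $\fb=\fj+\fa^{\ge0}$ acts on it, with $\fj$ as a transitive ideal. We show by induction on the dimension that this action is locally finite.

The stabilizer $\mathfrak s\subset\fj$ of $0$ acts nilpotently on the tangent space $T_0$, so it kills a nonzero vector. By the Poincar\'e--Birkhoff--Witt theorem, the $\fj$-module of formal vector fields is $\operatorname{Hom}_{U(\mathfrak s)}(U(\fj),T_0)$. Hence the centralizer of $\fj$ is isomorphic to $T_0^{\mathfrak s}\ne0$. It is negatively graded, so it has a nonzero center, which $\fb$ normalizes. In suitable homogeneous coordinates $v=(v',v'')$ this center is spanned by the fields $\partial/\partial v''$. Therefore
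\[
\fb(v')\subset\kappa[v'],\qquad \fb(v'')\subset\operatorname{span}(v'')+\kappa[v'].
\]
Induction and finite generation give local finiteness. The homogeneous elements of $\fj$ act nilpotently on a finite-dimensional submodule containing $v$. The Engel--Jacobson theorem now proves the assertion.

\emph{Step 2: there is $C$ such that $I^jf=0$ for homogeneous $f\in\gr$ and $j>C\deg f$.} Let $\Pi$ be a product of homogeneous elements of $\bar\fg$ with $(\Pi f)(0)\ne0$. Move to the left any factor which vanishes at $0$. This expresses $\ev\Pi$ through products of Lie words which do not vanish at $0$ and which together use each factor once. These Lie words have degrees $\le0$, with sum $-\deg f$. Those of degree $0$ contain no factor from $I$. The others contain boundedly many, by Step 1. So $\Pi$ has at most $C\deg f$ factors from $I$. Transitivity of $\bar\fg$ gives the assertion.

\emph{Step 3.} Let $\lambda(f)$ be the least $j$ with $I^{j+1}f=0$. Then $\lambda(fg)\le\lambda(f)+\lambda(g)$, the algebra $\bar\fg$ does not increase $\lambda$, and $I$ lowers it. The symbols of the $\eta_i$ form a basis of the vector fields. Hence any homogeneous function or field of degree $a$ increases $\lambda$ by at most $C(a+c)$.

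For $f\in S_y$ with homogeneous components $f_a$, put $o(f)=\min_a(a-\epsilon\lambda(f_a))$. For small $\epsilon>0$, every letter of $\cS$ raises $o$ by at least its mark. Indeed, its symbol is zero or lies in $\bar\fg$, and its other components have a margin of at least $\gamma$. Likewise $\cD$ raises $o$ by at least $-c+\epsilon$, since its components of degree $-c$ lie in $I$. So $\cS+(\cD,-c+\epsilon)$ is proper, a contradiction.
\end{proof}

\begin{proposition}\label{nocert}
Let $\mathcal V$ be a finite set of vector fields among the consequences of $\cT$, with marks at most $A$. Consider the Lie words in $\mathcal V$ with marks in $(0,A]$. Suppose that their products of mark $\ge a_0$ kill $X_1,\dots,X_n$. Then every Lie word in $\mathcal V$ of mark $0$ which contains a letter of mark $-c$ is nilpotent at $y$.
\end{proposition}
\begin{proof}
Let $\Pi$ be such a product, of mark $a$. By the chain rule, $\Pi f$ is a sum of multiples of products of functions $\Pi'(X_i)$, where the $\Pi'$ partition $\Pi$. A nonzero product has at least $a/a_0$ factors. By Lemma~\ref{nopair}, the order of each factor exceeds its mark. So $\ord\Pi f\ge a+\gamma a/a_0$, and the symbol of $\Pi$ kills any given element of $\gr$ when $a$ is large.

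Define $\fa_1\subset\fa$ as above, using only the letters $\mathcal V$. We have shown that $\fa_1^{>0}$ acts locally nilpotently. By the Poincar\'e--Birkhoff--Witt theorem, the $z_i$ lie in a finite-dimensional graded $\fa_1$-module. Let $\mathfrak l$ be a graded Levi factor of $\fa_1$. Its parabolic subalgebra $\mathfrak l^{\ge0}$ kills the functional $\ev$ on this module, and therefore so does $\mathfrak l$.

All weights are at most $c$, so a field of degree $-c$ which vanishes at $0$ is zero. Thus $\fa_1^{-c}$ lies in the radical. It then lies in the bracket of the radical with the grading derivation, so the ideal which it generates acts nilpotently. Finally, the linear parts of a Lie word of mark $0$ and of its symbol have the same nonzero eigenvalues.
\end{proof}

\section{Resolution Algorithm for Marked Systems}

Fix a union $W$ of components of $E$, and denote its preimages by the same letter. An ideal or a tower is \emph{vertical} if it is trivial outside $W$.

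\begin{theorem}\label{G}
If the null locus of $\cS$ lies in $W$, there is a canonical admissible vertical tower on which the transform of $\cS$ is nowhere null. Each center has constant invariant.
\end{theorem}

Here ``canonical'' means that no choices are made. Compatibility with open immersions is not claimed at this stage. Let $G(d)$ be the theorem for systems of defect at most $d$ at all null points. The statement $G(-1)$ is trivial.

\subsection{Order reduction}

\subsubsection{Levels}
A \emph{level} is a sequence $\iota=(w_1,\dots,w_\mu;c)$ with $w_1\ge\dots\ge w_\mu\ge c\ge0$ and $w_i>0$. We call $\cS$ \emph{prepared} for $\iota$ if every null point has a frame $x$ with these marks, and the threshold of every such frame is at least $c$. We then put
\[
\cS^\iota=\cS+(\cD_x,-c).
\]
This does not depend on $x$. Indeed, suppose it is proper at $y$. It depends only on the part of $x$ with marks $>c$, and this part is maximal. For another such part $(x',\delta')$, the matrix $(\delta'_ix_j)$ is invertible. So $\xi\mapsto\xi-\sum\xi(x_i')\delta_i'$ maps $\cD_x$ onto $\cD_{x'}$, and it preserves marks. At a point where the system is not proper, all functions and fields are consequences of every mark. We use this convention off the null locus as well.

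An \emph{order reduction} is a vertical tower, admissible for $\cS^\iota$, after which $(\cS')^\iota$ is nowhere proper.

\subsubsection{Points without a top pair}\label{top}
Let $c>0$. A proper point of $\cS^\iota$ has a \emph{top pair} if $\cS^\iota$ has a frame there with marks $w_1,\dots,w_\mu,c$.

At a proper point without a top pair, split $\cS^\iota$ along a maximal frame extending $x$. The additional marks are less than $c$. We obtain $\cT_H=\cS_H+(\cD_H,-c)$, where $\cS_H$ consists of coefficients of letters of $\cS$. This system has no pair. The threshold of $\cS_H$ is $c$, since otherwise that of $\cS$ would be smaller. So Proposition~\ref{cert} gives a Lie word $h$ on $H$.

Consequently \emph{$\cS$ remains prepared on every tower admissible for $\cS^\iota$}. Indeed, suppose that $\cS'+(\cD_x,-c')$ were proper for some $c'<c$. A top pair would give the function $1$ a positive mark. The word $h$ would get a positive mark and so be nilpotent, contrary to Lemma~\ref{persist}.

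We say that $\cS$ has \emph{class} $(\iota,d)$ if it is prepared and the proper points of $\cS^\iota$ without a top pair have defect at most $d$. Those of defect $d$ are called \emph{stuck}. They form a closed set defined by $\fg^0$-stable ideals, so its generic points are invariant. On admissible towers the class is preserved, and stuck points lie over stuck points.

\subsubsection{Auxiliary ideals}
A \emph{test} is an invariant stuck point $q$ on a vertical local tower admissible for $\cS^\iota$. Let $x$ be a maximal frame at $q$. Since $\fg^0$ is transitive on the variables $u$, an element of $\cO_q$ has order zero only if it is a unit.

Suppose that $\fc\cO_q=\sigma\fc'$, where $\sigma$ is a monomial and $\ord\fc'<\infty$. We then call $\fc$ \emph{visible} at $q$. We call it \emph{free} at $q$ if moreover some element of $\fc'$ of least order has initial form outside $\kappa[[u]][x]$. An ideal generated by a monomial is not free. If $x$ is empty, all other visible ideals are free.

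\begin{lemma}\label{rounds}
Let $\cS$ have class $(\iota,d)$. Assume that order reduction is available for the systems of class $(\iota,d-1)$ which contain a transform of $\cS$. Let $\fc$ be a vertical ideal which, at each test where it is visible, is free or generated by a monomial. Then after an admissible vertical tower, $\fc$ is generated by a monomial at every invariant stuck point.
\end{lemma}
\begin{proof}
The smallest $\cD$-stable ideal containing $\fc$ is vertical and generated by monomials. Principalize it by \ref{P}. The centers are toroidal, and we give them scale $0$. Now $\fc=\sigma\fc'$, where $\fc'$ vanishes identically on no stratum.

Let $w\in\gamma\mathbb Z$ be the largest order of $\fc'$ at a stuck point, and suppose that $w>0$. Then $\cS+(\fc',w)$ has class $(\iota,d-1)$. Indeed, otherwise it would have a stuck point at a test with $\ord\fc'=w$, and its weighting there would be unchanged. Split it along $x$. Since $\fc$ is free, a function of positive mark on $H$ has nonzero symbol. By Lemma~\ref{nopair} there is a new pair, so the defect has dropped.

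Apply order reduction to $\cS+(\fc',w)$. Afterwards $e^{-w}\fc'$ has order less than $w$ at all stuck points. Repeat until $w=0$ or no stuck point is left.
\end{proof}

\subsection{Local uniformization}

A valuation $\nu$ centered on $Y$ is \emph{invariant} if $\nu(\xi f)\ge\nu(f)$ for all $f$ and all letters $\xi$ of mark $0$. We extend it to $B_+$ as the Gauss valuation with $\nu(t)=-\min_i\nu(x_i)/w_i$. The extension is invariant, and so is its center.

\begin{proposition}\label{LU}
Assume $G(d-1)$. Suppose that the null locus of $\cN$ lies in $W$, and that its letters of mark $0$ span a subspace of codimension at most $d$ in each $\cD(y)$. For every invariant valuation $\nu$ there is an admissible vertical local tower on which $\cN'$ is not null at the center of $\nu$.
\end{proposition}
\begin{proof}
We use induction on the height of $\nu$. We may thus assume that the center $\eta$ of the next coarser valuation is not null. Let $p$ be the center of $\nu$, and let $c$ be the threshold at $p$ for the empty frame. By Lemma~\ref{acc} it suffices to increase $c$. Shrink $Y$ so that $\cN$ is prepared for $\iota=(\,;c)$. If $\cN^\iota$ has defect less than $d$ at $p$, which includes the case $c=0$, $d>0$, we apply $G(d-1)$ to it near $p$. If $c=d=0$, we apply the monomial case \ref{mon} below, which uses only \ref{P}.

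Otherwise $p$ is stuck and has no pair. Let $\ff,\fg$ be the consequences of $\cN^\iota$, and take $h$ from Proposition~\ref{cert}. Let $\fa_j$ be the smallest $\fg^0$-stable ideal containing $h^j(\cO_p)$. Since $h$ is not nilpotent, $\cD(\fa_j)$ generates the unit ideal. As $\ff^c\cD\subset\fg^0$, we get $\ff^c\subset\fa_j$. In particular $\fa_j$ is vertical.

The ideal $\ff^c$ is trivial at $\eta$, so $\nu(\ff^c)<L\nu(\m_p)$ for some $L$. The decreasing ideals $\fa_j+\m_p^L$ stabilize. Hence $\nu(\fa_j)=\nu(\fa_{j+1})$ for some $j$.

Apply Lemma~\ref{rounds} to $\fa_j\fa_{j+1}$. Its hypotheses hold because the corank is at most $d$: stuck points have empty frames, and $G(d-1)$ supplies the order reductions. Suppose that the new center $q$ of $\nu$ is stuck. The letters of mark $0$ span the values of $\fg^0$ there, so $\m_q=\{\ord>0\}$ is $\fg^0$-stable. Both ideals are then generated by monomials, and by the same monomial $\sigma$, since their values agree. But $h$ vanishes at $q$, so $h(\sigma\cO_q)\subset\sigma\m_q$. This gives $\fa_{j+1}\subset\sigma\m_q$, a contradiction. So $q$ is not stuck, and $G(d-1)$ applies near it.
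\end{proof}

\subsection{Adequate ideals}

\begin{definition}
Let $\cS$ have class $(\iota,d)$. A vertical ideal is \emph{adequate} if it is free at every test at which it is visible.
\end{definition}

\begin{proposition}\label{adequate}
Assume $G(d-1)$. There is a largest adequate ideal, and it is $\fg^0$-stable.
\end{proposition}
\begin{proof}
If a sum of ideals is visible, one summand is visible with the same $\sigma$ and the same order. So a sum of adequate ideals is adequate. Saturating under $\fg^0$ changes neither $\sigma$ nor the order. It remains to find one adequate ideal.

\emph{Step 1: reduction to the empty frame.} The subring $\kappa[[u]][x]$ of the graded ring contains every factor of each of its nonzero elements. So the product of an adequate ideal with any vertical ideal is adequate. Similarly, take an adequate ideal on an \'etale neighborhood and extend it vertically to a finite cover of $Y$. The norms of its sections generate an ideal which is adequate over the image of the neighborhood. Indeed, the norm of a general section has least order, and is divisible by that section.

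The problem is therefore \'etale local. By \ref{top} and Lemma~\ref{split} we may replace $Y$ by $H$. So $Y$ is affine, the corank is at most $d$, the stuck points have no pair, and one Lie word $h$ is non-nilpotent at all of them. We need a vertical ideal which is not generated by a monomial at any test.

\emph{Step 2: the ideal.} Let $A\ge\gamma$ bound the marks of the letters. Let $\cN$ consist of the consequences of $\cS^\iota$ with marks in $[0,A]$. Its null locus lies in $W$. By Proposition~\ref{LU}, each invariant valuation is centered on an affine local tower $U$ on which the transform of $\cN$ is nowhere null. Let $e_U$ be the corresponding product of the variables $t^{-1}$.

The centers and coordinate rings in this tower are generated by elements $gt^\beta$ with $g\in\cO(Y)$, and by inverses of such elements. Hence finitely many values $\nu(g)$ determine whether $\nu$ is centered on $U$, and determine $\nu(e_U)$. The invariant valuations are compact in the constructible topology, so finitely many $U$ suffice.

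Let $\sigma_W$ be an equation of $W$. Since the towers are vertical, all the $|\nu(t)|$ are bounded by a multiple of $\nu(\sigma_W)$. So, when $\nu(\sigma_W)>0$, we may replace each $\nu(g)$ by the value of the ideal $(g,\sigma_W^L)$, for a fixed large $L$. Let $\fc$ be the product of these finitely many ideals.

\emph{Step 3: comparison of two towers.} Suppose that $\fc$ is generated by a monomial at a test $q$, on a tower where the letters are divided by powers of $e$. Then so is each factor of $\fc$. The transform of $\cN$ is null at $q$. Let $\nu$ be the valuation of Lemma~\ref{null}(2). Let $\nu_0$ be the monomial valuation of the stratum through $q$ with the same values on the boundary equations. Their restrictions to $Y$ are invariant and agree on the factors of $\fc$. So they are centered on a common $U$, and
\[
\nu(e_U)=\nu_0(e_U),\qquad \nu(e)=\nu_0(e).
\]
If $\nu(e_U)\le\nu(e)$, then Lemma~\ref{null}(1) shows that $U$ has a null point. Here we use that restrictions and Gauss extensions of divisorial valuations are divisorial. Hence $\nu_0(e_U)>\nu_0(e)$.

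Let $\Pi$ be a word of mark $a$ in the positively marked fields of $\cN$, and let $g\in\cO(Y)$. Since $e_U^{-a}\Pi g$ is regular on $U$, on the tower of $q$ we have
\[
\nu_0\bigl(e^{-a}\Pi(gt^\beta)\bigr)\ge a\bigl(\nu_0(e_U)-\nu_0(e)\bigr)+\nu_0(t^\beta).
\]
This is positive for large $a$, and then the function vanishes on the stratum. The free coordinates at $q$ can be chosen of the form $gt^\beta$. So can the logarithmic derivatives of the boundary equations along the transformed letters. Thus the transforms of words of large mark kill the variables of $S_q$.

By Proposition~\ref{nocert}, applied to the transforms of the letters of $\cS^\iota$, the word $h$ is nilpotent at $q$. This contradicts Lemma~\ref{persist}.
\end{proof}

\subsection{The algorithm}

\subsubsection{The monomial case}\label{mon}
Let $\cS$ be prepared for a level with $c=0$. Splitting $\cS^\iota$ along $x$ gives a system containing $(\cD_H,0)$. Its ideals $\ff^a$ are $\cD_H$-stable, hence generated by monomials, and $\fg^a=\ff^a\cD_H$. So the Rees algebra $\bigoplus\ff^at^a$ of $\cS^\iota$ is \'etale locally generated by the $x_it^{w_i}$ and finitely many boundary monomials.

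Apply \ref{P} to this algebra. Each center is invariant under the coordinate torus, so it is given by weights on $x$ and on the boundary equations. By maximality the weight of $x_i$ is exactly $w_i$. Hence the center is admissible for $\cS^\iota$, and the same description holds after the blow-up. The resulting tower is an order reduction.

\subsubsection{Proof of Theorem~\ref{G}}
Assume $G(d_0-1)$, and consider systems of defect at most $d_0$ and bounded corank. We construct order reduction in class $(\iota,d)$, for $d\le d_0$. We use descending induction on $\mu$, which is bounded by the corank, and then induction on $d$. By \ref{mon} we may assume that $c>0$.

Suppose that $d\ge0$. Apply Lemma~\ref{rounds} to the largest adequate ideal. Afterwards there is no stuck point, so the class is $(\iota,d-1)$.

Suppose that $d=-1$. Then $\cT=\cS^\iota$ has a frame with marks $w_1,\dots,w_\mu,c$ at each null point. Let $c'$ be the least threshold of such a frame. If $c'\le c$, then $\cT$ is prepared for $(w_1,\dots,w_\mu,c;c')$, and we apply order reduction at that level. Repeat with the transform of $\cT$. The numbers $c'$ increase, so by Lemma~\ref{acc} eventually no threshold is at most $c$. This says that $(\cS')^\iota$ is nowhere proper.

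Finally, any $\cS$ is prepared for $(\,;c)$, where $c$ is its least threshold. Apply order reduction repeatedly. By Lemma~\ref{acc} the null locus eventually becomes empty. Every center comes from \ref{P}, and no choice has been made. \qed

\section{Resolution of Foliations}

A tower is \emph{$\cF$-invariant} if its centers are preserved by the Euler fields and by the lifts of the sections of $\cF$. These fields are then logarithmic and lie in the transform $\cF'$. In this section, ``invariant point'' refers to the foliation on the variety at hand.

\subsection{Elementary singularities}

Let $r$ be the rank of $\cF$, and let $j$ be the rank of $\cF(y)\to\cD(y)$. Near $y$ choose $\zeta_1,\dots,\zeta_j\in\cF$, and closed logarithmic forms $\omega_a$ with $\omega_a(\zeta_b)=\delta_{ab}$. The common kernel $\cF''\subset\cF$ of the $\omega_a$ is closed under brackets, vanishes at $y$, and maps onto the isotropy algebra. On a tower we add the Euler fields to the $\zeta_a$, and the forms $dt/t$ to the $\omega_a$.

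Let $\tau(y)$ be the codimension, in the isotropy algebra, of the cone of elements which are nilpotent on the normal space. It is the largest number of sections $v_1,\dots,v_\tau\in\cF''$ with no nontrivial nilpotent $\kappa$-linear combination. The \emph{type} of $y$ is the pair $(r-j,-\tau)$, ordered lexicographically. It is upper semicontinuous. By Lemma~\ref{persist}, it does not increase on invariant towers. Since $\tau$ is at most the dimension of the normal space, for foliations of fixed codimension there are only finitely many types below a given one.

\begin{lemma}\label{elem}
\begin{enumerate}
\item The elementary locus is open.
\item On an $\cF$-invariant tower, points over elementary points are elementary.
\item Let $\nu$ be a divisorial valuation centered at an elementary point. Every rational section $\xi$ of $\cF$ with $\nu(\xi)\ge0$ lies in $\cF\otimes\cO_\nu$.
\end{enumerate}
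\end{lemma}

Taking determinants in (3) shows that $\cF$, together with the non-invariant part of $E$, is log canonical.

\begin{proof}
(1) A nonabelian finite-dimensional Lie algebra has a nonzero element which is nilpotent in every finite-dimensional representation. So elementary isotropy is abelian. It also follows that a locally free $\cF$ fails to be elementary exactly when some nonzero element of the isotropy algebra has the same nonzero eigenvalues, with multiplicities, on $\cD(y)$ and on $\cF(y)$. This is a closed condition on the projectivization of $\cF$.

(2) Let $y$ be elementary, and take a basis $\zeta_a,v_i$ of $\cF$ with $v_i\in\cF''$. Combinations of the $v_i$ act nilpotently on $\cF(y)$, because the isotropy is abelian. Let $\mathcal G$ be the free module spanned by the lifted basis and the Euler fields. At a point over $y$, its isotropy consists of combinations of the $v_i$. The nonzero ones are nilpotent on $\mathcal G$ but not on $\cD$, by Lemma~\ref{persist}. So $\mathcal G$ satisfies the isotropy condition there, and by the proof of (1) also nearby.

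At the generic point of a boundary divisor, a vanishing field has zero linear part. So $\mathcal G$ has no isotropy there. Hence it is saturated in codimension one, and $\mathcal G=\cF'$.

(3) Otherwise there is $\xi=\sum a_i\xi_i$ with $\nu(\xi)>0$, where $(\xi_i)$ is the above basis and the $a_i\in\cO_\nu$ are not all in $\m_\nu$. Its residue is a nonzero isotropy element. Consider $\nabla=\sum a_iL_{\xi_i}$ on rational forms. On the annihilator of $\cF$ it equals $L_\xi$, which is topologically nilpotent because $\nu(\xi)>0$. On the quotient, which is dual to $\cF$, it is topologically nilpotent by the proof of (2). So $\nabla$ is nilpotent on $\Omega\otimes\kappa(\nu)$, where it is the linear part of the residue. This is a contradiction.
\end{proof}

The non-elementary locus and the loci defined by the type are preserved by the formal flows of $\cF$. So their generic points are invariant.

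\subsection{The vertical step}\label{vertical}

Let $p\in X$ be an invariant non-elementary point of type $\rho=(r-j,-\tau)$. Let $(R,\m)$ be the strict henselization of $\cO_{X,p}$.

\begin{proposition}\label{vert}
Let $Y\to\Spec R$ be an $\cF$-invariant tower whose closed fiber $W$ is a union of boundary components. Suppose that $\cF_Y$ is elementary outside $W$. Then there is a canonical $\cF_Y$-invariant vertical tower over $Y$ with no non-elementary point of type $\rho$.
\end{proposition}

The proof occupies the rest of this subsection.

\subsubsection{Adequate pairs}
Let $q$ be an invariant point on a tower $Y'$. The linear parts of the sections of $\cF_{Y'}$ vanishing at $q$ generate an associative algebra on $V_q$. Let $\fr_q$ be the module of those sections whose linear part lies in its radical. It contains $\m_q\cF_{Y'}$. It is a Lie ideal of $\cF_{Y'}$, since derivations preserve the radical in characteristic zero.

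Let $M\subset\cF_Y$ and $\fb\subset\cO_Y$ be coherent, and contain $\m^L\cF_Y$ and $\m^L$ for some $L$. Consider $\cF_Y$-invariant vertical towers $Y'\to Y$, with a product $e$ of the new variables $t^{-1}$ such that $e^{-1}M$ and $e^{-1}\fb$ are regular. We call $(M,\fb)$ \emph{adequate} if on each of them
\[
e^{-1}M\subset\fr_q,\qquad e^{-1}\fb\subset\m_q
\]
at all invariant non-elementary points $q$ of type $\rho$.

Sums of adequate pairs are adequate, and so are their saturations under $\cF_Y$. If an adequate pair exists, take the largest one and apply Theorem~\ref{G} to
\[
(\cF_Y,0)+(M,1)+(\fb,1).
\]
By Lemma~\ref{null}(2), the transform would be null at any invariant non-elementary point of type $\rho$. So no such point remains.

It therefore suffices to find one adequate pair. We may look for it over $\widehat R$, because pairs containing a power of $\m$ descend.

\subsubsection{The center manifold}
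Choose $v\in\cF''$ whose linear part at $p$ is general: it has the fewest zero eigenvalues and the most distinct eigenvalues. Let $s$ be the semisimple part of $v$ on $Q_p$. It preserves every $v$-stable submodule. Since $v$ vanishes at $p$, the boundary equations can be chosen of $s$-weight zero. The functions of nonzero weight thus cut out a coordinate subspace $Z$, transverse to the boundary. Its conormal bundle splits by weights as $C=\bigoplus_{\lambda\ne0}C_\lambda$.

Both $Z$ and the $C_\lambda$ are defined over $\widehat R$. Indeed, a finite $\widehat R$-module with an action of $v$ splits into a part on which $v$ is topologically nilpotent and a part on which it is bijective. The second part of $\widehat R$ generates the ideal of $Z$. The first part of $\End(C)$ is an $\cO_Z$-algebra whose base change is $\prod\End(C_\lambda)$. Its central idempotents are defined over $\cO_Z$, which is strictly henselian.

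Let $q$ be a point over $p$, on an invariant tower, at which $v$ vanishes. All points of type $\rho$ over $p$ are of this kind, because $v$ is killed by the forms $\omega_a$ and $dt/t$. The semisimple part of $v$ on $Q_q$ extends $s$ and kills the variables $t$. It defines $Z_q$ and $C_{q,\lambda}$ in the same way. Outside the boundary these are the pullbacks of $Z$ and $C_\lambda$. Since $Z_q$ is transverse to the boundary, it is the strict transform of $Z$.

\begin{lemma}\label{dich}
If $Z_q\smallsetminus W$ contains an invariant point $z$, then $\cF$ preserves $Z$ and each $C_\lambda$.
\end{lemma}
\begin{proof}
The fibers $\cF'(z)$ and $\cD(z)$ are graded by $s$. Since $z$ is invariant, the image of $\cF'(z)$ is tangent to $Z_q$, so it has weight zero. A homogeneous element of nonzero weight in $\cF'(z)$ thus lies in the isotropy algebra. It shifts weights, so it acts nilpotently. As $z$ is elementary, it is zero.

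Hence $\cF|_Z$ has weight zero at the generic point. The natural graded maps from $\cF|_Z$ to $C^\vee$, and then to $\operatorname{Hom}(C_\lambda,C/C_\lambda)$, must therefore vanish.
\end{proof}

Let $\Sigma\subset W\subset Y$ be the closed set where $v$ vanishes.

\subsubsection{The case where $Z$ or some $C_\lambda$ is not preserved}
Let $\fb_0$ be the smallest $\cF_Y$-stable ideal containing the ideal of the strict transform of $Z$. The generic points of its zero set are invariant. By Lemma~\ref{dich}, $\fb_0$ contains some $\m^L$ near $\Sigma$. Put $\fb=\fb_0+\m^L$.

Let $q$ and $e$ be as in the definition of adequacy. If $f$ vanishes on the strict transform of $Z$, then $f/e$ vanishes on $Z_q$, and hence at $q$. The lifts of $\cF_Y$ kill $e$ and preserve $\m_q$. So $e^{-1}\fb\subset\m_q$, and $(\fb\cF_Y,\fb)$ is adequate.

\subsubsection{Traces}
From now on $\cF$ preserves $Z$ and the $C_\lambda$. Its action on a generator of $\det C_\lambda$ defines a linear map $\theta_\lambda\colon\cF\to\cO_Z$. On $Z_q$ this generator is a Laurent monomial times a generator of $\det C_{q,\lambda}$. Hence $\theta_\lambda$ is regular on the whole transform $\cF'$. If $\xi$ vanishes at $q$, then $\theta_\lambda(\xi)(q)$ is the trace of its linear part on $C_{q,\lambda}$.

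Because $v$ is general, each element of $\cF''$ is nilpotent along $Z$ at $p$, and has a single eigenvalue on each $C_\lambda$. So the nilpotent cone at $p$ is the common kernel of the $\theta_\lambda$. Choose $\tau$ of them, forming $\theta\colon\cF\to\cO_Z^\tau$, so that $\theta(v_1),\dots,\theta(v_\tau)$ is a basis.

Let $q$ be invariant, of type $\rho$, and over $p$. In the Lie algebra of linear parts at $q$, the nilpotent cone lies in $\ker\theta$ and has the same codimension $\tau$. So it equals $\ker\theta$, which is an ideal with abelian quotient. By Engel's theorem:
\begin{equation}\label{rad}
\text{this Lie algebra is solvable, and }\ker(\omega_a,dt/t,\theta)\subset\fr_q.
\end{equation}

\subsubsection{The case $r-j>\tau$}
Let $M\subset\cF_Y$ be the common kernel of the forms $\omega_a$ and $dt/t$, and of $\theta$ on the strict transform of $Z$. Take $q\in\Sigma$ and $z\in\Spec Q_q\smallsetminus W$. Since $r-j>\tau$, the module $M$ has nonzero image in the fiber of $\cF_Y$ at $z$. So it contains a field which is not nilpotent at $z$.

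Let $n$ be the rank of $\Omega_Y$. Let $\fn$ be generated by $\langle M,\Omega_Y\rangle$ and the entries of all $n$-fold products of matrices of the operators $L_\xi$, $\xi\in M$. We have just shown that $\fn\supset\m^{L-1}$ near $\Sigma$, for some $L$.

Suppose that $e^{-1}M$ is regular on $Y'$. Let $\nu$ be a boundary divisor of $Y'$, with uniformizer $\pi$. We claim that $\nu(\fn)\ge\nu(e)$. Let $\Lambda$ be the stalk at $\nu$ of $\Omega_{Y'}$ modulo the new forms $dt/t$. It contains $\Omega_Y\otimes\cO_\nu$, and $L_\xi\Lambda\subset e\Lambda$ for $\xi\in M$. Choose a basis $b_i$ of $\Lambda$ such that the $\pi^{d_i}b_i$, with $d_i$ increasing, form a basis of $\Omega_Y\otimes\cO_\nu$. Modulo $e$, all the $L_\xi$ are linear and strictly triangular in the latter basis. This proves the claim.

It follows that $e^{-1}\m^{L-1}$ is regular over $\Sigma$, so $e^{-1}\m^L$ vanishes there. By \eqref{rad}, the pair $(M+\m^L\cF_Y,\m^L)$ is adequate.

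\subsubsection{The case $r-j\le\tau$}
We show that every invariant point $q$ of type $\rho$ over $p$ is elementary. Then every pair is adequate.

At the generic point of $Z_q$ the foliation is free and $\theta$ is surjective. So $r-j=\tau$, and the $\zeta_a$, the Euler fields and the $v_i$ form a basis there. Their exterior product is $g$ times a generator of $\det\cF'$, where $g\in\cO_q$ does not vanish identically on $Z_q$.

By \eqref{rad}, we can triangularize the linear parts on the conormal space of $Z_q$. Choose $y_1,\dots,y_\tau$ in the ideal of $Z_q$ whose differentials belong to a triangular basis and have independent diagonal characters. Then $\Delta=\det(v_iy_l)$ has order exactly $\tau$ in $Q_q$, and order at least $\tau$ along $Z_q$. So each factor of $\Delta$ has the same order at the closed point as along $Z_q$. Since $g$ divides $\Delta$, it is a unit.

Thus the fields above form a basis of $\cF'$ at $q$. The isotropy is spanned by the $v_i$, so $q$ is elementary by Lemma~\ref{persist}. This proves Proposition~\ref{vert}. \qed

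\subsection{Induction on codimension}

\subsubsection{Extension of centers}\label{ext}
Let $Y\to X$ be an $\cF$-invariant tower. Let $U$ be a torus-invariant open subset of $Y$, or the base change of $Y$ to the local rings of finitely many points of $X$ of equal codimension. Let $J$ be an invariant center on $U$ with constant invariant. In the second case we assume that $J$ lies in the closed fibers.

Take the largest extensions to $Y$ of the ideals $J_a$, for $a$ up to the largest weight. They generate an invariant Rees algebra. Applying \ref{P} to it gives an $\cF$-invariant tower with centers over the closure of $V(J)$. Over $U$ this tower is the blow-up of $J$, up to trivial steps. By iterating, we extend towers canonically from $U$ to $Y$.

\begin{theorem}\label{fol}
For every foliation $\cF$ on $(X,E)$ there is a canonical $\cF$-invariant tower, with centers over the non-elementary locus, on which the transform of $\cF$ is elementary. It is functorial for smooth morphisms, up to trivial steps.
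\end{theorem}
\begin{proof}
Fix the codimension of $\cF$. We use induction on a bound $\rho$ for the types of the non-elementary points. For $d=1,2,\dots$ we perform three operations on the current tower.
\begin{enumerate}
\item[(a)] Remove the closed set of non-elementary points of type $\rho$. Resolve the foliation on the complement by induction, and extend the tower by \ref{ext}.
\item[(b)] Let $Z_d\subset X$ be the image of the non-elementary locus. It is $\cF$-invariant. It is closed, because the quotient of the tower by its torus is proper over $X$. Principalize the pullback of its ideal by \ref{P}.
\item[(c)] Each generic point $p$ of $Z_d$ has type $\rho$. For those of codimension $d$, take the tower of Proposition~\ref{vert}. It is canonical, so it descends to $\cO_{X,p}$. Extend these towers by \ref{ext}. Points with the same sequence of weights are treated simultaneously, and different sequences are taken in an order fixed once and for all.
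\end{enumerate}
After (c), no non-elementary point of type $\rho$ lies over these points $p$. So the next operation (a) makes the foliation elementary over them. By Lemma~\ref{elem}(2) and induction, $Z_{d+1}$ has codimension at least $d+1$. The process therefore ends. If no non-elementary point has type $\rho$, the process reduces to the one for the previous bound. So the result does not depend on $\rho$.

Let $\tilde X\to X$ be smooth. It preserves types, the non-elementary locus and codimensions. It is also compatible with \ref{P} and \ref{ext}. So only (c) needs comment.

Let $R\to\tilde R$ be the map of strict henselizations at $p$ and at a generic point of its fiber. The relative vector fields lie in the foliation, and their constants in $\tilde R/\m^L\tilde R$ form $R/\m^L$. Hence pullback identifies the vertical ideals over $R$ with those over $\tilde R$ which are stable under these fields. The same holds for vertical invariant towers and for invariant points in the closed fiber.

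For a marked system, pullback means lifting the letters by means of relative coordinates and adding the relative fields with mark $0$. Every $\cF_Y$-stable pair over $\tilde R$ defines the pullback of a system over $R$. Pullback only adds variables of weight zero to the Taylor rings. So it preserves thresholds, defects, orders and tests. Consequently the largest adequate pairs and ideals correspond, and so do the towers.

This argument includes the projections $Y\times\mathbb G_m\to Y$. So trivial steps do not affect later ones.
\end{proof}

\subsection{Final Conclusions}\label{final}

\subsubsection{Ground fields and group actions}
The tower of Theorem~\ref{fol} is canonical, so it commutes with automorphisms of $\mathbb C$. Data over an arbitrary field $k$ are defined over a finitely generated subfield. Embed this subfield in $\mathbb C$, descend the tower to it, and extend scalars to $k$. The result is independent of the choices and commutes with field extensions. It is preserved by the automorphisms of the data over every extension field, and hence by group actions.

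\subsubsection{Proof of Theorem~\ref{main}}
Principalize $\cI$ by \ref{P}. Then apply Theorem~\ref{fol} to the transform of $\cF$. This transform contains the Euler fields, so all centers are torus-invariant. They are smooth and adapted to the boundary, so $\cI$ remains monomial. The quotient statements in (1) and (6) hold for every such sequence of cobordant blow-ups, as in \cite{W}. Being elementary is local in the smooth topology, so it descends to the quotient stack. Log canonicity follows from Lemma~\ref{elem}(3). \qed

\subsubsection{Proof of Theorem~\ref{nonemb}}
After resolving $Y$, apply Theorem~\ref{fol} to $\cF_1,\dots,\cF_l$ in this order. A tower which is invariant for one of these foliations is invariant for all smaller ones. By Lemma~\ref{elem}(2), these remain elementary. \qed

\end{document}
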